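\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}

\newcommand{\eps}{\epsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\poly}{\operatorname{poly}}

\title{Linear-size Hypergraph and Code Sparsifiers in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
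\maketitle

\begin{abstract}
A $(1\pm\eps)$ cut-sparsifier of a hypergraph is a reweighted sub-hypergraph in which every cut keeps its weight up to a factor $1\pm\eps$. For graphs on $n$ vertices, Batson, Spielman and Srivastava find sparsifiers with $O(n/\eps^2)$ edges in polynomial time. For hypergraphs, the best polynomial-time bound has been $O(n\log n/\eps^2)$ hyperedges since the work of Chen, Khanna and Nagda [FOCS 2020]. Efficient sparsifiers for $n$-dimensional linear codes also lose a logarithmic factor. Sparsifiers of size $O(n/\eps^2)$ for binary codes were recently obtained by Basu, Kothari, Meka and Tudose, but their construction takes time exponential in $n$.

We give a randomized \emph{polynomial-time} algorithm that finds sparsifiers of size $O(n\eps^{-2}\log(2/\eps))$ for weighted hypergraphs of any arity and for weighted linear codes over any field. The dependence on $n$ is optimal, and the dependence on $\eps$ is optimal up to the factor $\log(2/\eps)$. More generally, the algorithm preserves the weight of the complement of every flat in a matroid of rank $n$, given only a rank oracle. It can be applied to the output of the known streaming algorithms, which then return sparsifiers of linear size.

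The proof rests on a decomposition theorem. After setting aside a small fraction of the elements, we compute a polynomially long list of small cuts, such that every cut is a disjoint union of listed cuts and a remainder of low entropy. A discrepancy walk balances the listed cuts explicitly. Its randomness balances the remainders, which the algorithm never has to find.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about how small a hypergraph sparsifier an efficient algorithm can produce.

Let $H=(V,E,w)$ be a weighted hypergraph on $n$ vertices. A set $S\subseteq V$ \emph{cuts} a hyperedge if the hyperedge has vertices both inside and outside $S$. A $(1\pm\eps)$ \emph{cut-sparsifier} is a new weight function $\hat w:E\to\R_{\ge0}$ such that
\[
\sum_{e\text{ cut by }S}\hat w_e\ \in\ (1\pm\eps)\sum_{e\text{ cut by }S}w_e\qquad\text{for every }S\subseteq V.
\]
Its \emph{size} is the number of hyperedges with nonzero weight.

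For graphs, Bencz\'ur and Karger \cite{BK96} obtained size $O(n\log n/\eps^2)$ by importance sampling. Batson, Spielman and Srivastava \cite{BSS12} removed the logarithm with a polynomial-time algorithm, and their bound of $O(n/\eps^2)$ is optimal \cite{ACK16}. For hypergraphs, Chen, Khanna and Nagda \cite{CKN20} matched the Bencz\'ur--Karger bound. Quanrud \cite{Qua24} extended it to $k$-cuts, and Liu and Zhang \cite{LZ26} recently proved it for spectral sparsifiers. Khanna, Putterman and Sudan implemented importance sampling in dynamic streams \cite{KPS24b}. They then showed that, in insertion-only streams, the space needed is within polylogarithmic factors of the size of a static sparsifier \cite{KPS25b}. Cohen-Addad, Woodruff, Xie and Zhou \cite{CWXZ25} narrowed this gap further. All of these hypergraph constructions sample, and all of them pay a factor $\log n$ in the size.

The same holds for \emph{code sparsification} \cite{KPS24a}, where one reweights a few coordinates of an $n$-dimensional linear code so as to preserve the weight of every codeword. Polynomial-time algorithms lose at least a factor $\log n$ \cite{Qua24,KPS25a}. Building on the linear-size $\ell_1$ sparsifiers of Reis and Rothvoss \cite{RR26}, Basu, Kothari, Meka and Tudose \cite{BKMT26} showed that binary codes have sparsifiers of size $O(n/\eps^2)$. Their algorithm has one constraint for each codeword and takes time $2^{O(n)}$. Two questions arise:
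\begin{enumerate}
\item Can a hypergraph be sparsified to linear size in polynomial time, as a graph can?
\item Can linear-size code sparsifiers be found without examining all the codewords?
\end{enumerate}

\subsection{Our Contributions}

The answer to both questions is yes. We begin with hypergraphs. The \emph{$k$-cut} of a partition of $V$ into $k$ parts is the set of hyperedges that meet at least two parts.

\begin{theorem}\label{thm:hyper}
There is a randomized polynomial-time algorithm that, given a weighted hypergraph on $n$ vertices and $\eps\in(0,1)$, returns with high probability a $(1\pm\eps)$ cut-sparsifier with
\[
O\!\left(\frac{n}{\eps^2}\log\frac2\eps\right)
\]
hyperedges. The sparsifier also preserves all $k$-cuts, for all $k$, to within $1\pm\eps$.
\end{theorem}

The size does not depend on the arity, the number of hyperedges or the weights. The polynomial bounding the running time does not depend on $\eps$. For codes we obtain the same bound, with no dependence on the field.

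\begin{theorem}\label{thm:code}
Let $\F$ be a field. There is a randomized polynomial-time algorithm that, given $a_1,\dots,a_m\in\F^n$, weights $w\in\R_{\ge0}^m$ and $\eps\in(0,1)$, returns with high probability weights $\hat w\in\R_{\ge0}^m$ with $O(n\eps^{-2}\log(2/\eps))$ nonzero entries such that
\[
\sum_{i:\langle a_i,y\rangle\ne0}\hat w_i\ \in\ (1\pm\eps)\sum_{i:\langle a_i,y\rangle\ne0}w_i\qquad\text{for every }y\in\F^n.
\]
\end{theorem}

In particular, a Cayley graph on $\F_2^n$ with $m$ generators can be spectrally sparsified to $O(n\eps^{-2}\log(2/\eps))$ generators in time $\poly(n,m)$.

Both theorems are cases of a statement about matroids. Following Quanrud \cite{Qua24}, we call the complement of a flat a \emph{quotient}.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a rank oracle for a matroid of rank at most $n$ on $m$ elements, nonnegative weights, and $\eps,\beta\in(0,1)$, runs in time $\poly(m/\beta)$. With probability at least $1-\beta$, it returns nonnegative weights on $O(n\eps^{-2}\log(2/\eps))$ elements that preserve the weight of every quotient to within $1\pm\eps$.
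\end{theorem}

Quanrud's algorithm gives size $O(n\log m/\eps^2)$ in this setting. Finally, our algorithm can be run at the end of a stream.

\begin{corollary}\label{cor:stream}
Suppose that a hypergraph on $n$ vertices, of arity at most $r$, is given by a stream with at most $k$ deletions. One can maintain a sketch of $\widetilde O(nr\log(k+2)/\eps^2)$ bits from which, with high probability, a $(1\pm\eps)$ cut-sparsifier of size $O(n\eps^{-2}\log(2/\eps))$ is recovered. The recovery uses polynomial time and working memory in addition to that of \cite{KPS25b}.
\end{corollary}

\paragraph{What remains open.} Our size exceeds the lower bound $\Omega(n/\eps^2)$ by the factor $\log(2/\eps)$, which the exponential-time construction of \cite{BKMT26} avoids for binary codes. Our algorithm is randomized and does not certify its output, so the deterministic construction asked for in \cite{BKMT26} is not achieved. We also do not treat spectral sparsification of hypergraphs.

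\paragraph{Related Work.} Sparsification by repeated partial coloring is the framework of Reis and Rothvoss \cite{RR20,RR26}, and our colorings come from the walk of Lovett and Meka \cite{LM15}. Controlling the small \emph{connected} sets explicitly is an idea of Bilu and Linial \cite{BL06} for bounded-degree graphs. Bansal, Svensson and Trevisan \cite{BST19} used it for hypergraph sparsifiers with additive error. Random sampling in matroids was developed by Karger \cite{Kar98}. Counting cuts by showing that each is a likely outcome of one random experiment goes back to random contraction \cite{KS96}; a percolation version appears in \cite{EST24}. Our encoding of forests by their degrees is in the spirit of Postnikov's analysis of root polytopes \cite{Pos09}.

\subsection{Technical Overview}

For this overview, take unit weights and let $p$ be a large constant times $n/m$. We want to remove a constant fraction of the elements while changing every quotient by a relative error $O(\sqrt{p\log(1/p)})$. Repeating this step proves the theorem, because the errors grow geometrically and the last step dominates.

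\subsubsection{Partial Coloring and Its Bottleneck}

It suffices to find $x\in[-1,1]^E$, with a constant fraction of its entries equal to $-1$, such that
\begin{equation}\label{eq:goal}
\Big|\sum_{e\in B}x_e\Big|=O\big(\sqrt{p\log(1/p)}\big)\cdot|B|\qquad\text{for every quotient }B.
\end{equation}
The new weights are then $1+x_e$. Independent signs do not work when $p$ is constant. If the matroid consists of $n$ independent bundles of $m/n$ parallel elements, a constant fraction of the bundles receive only minus signs.

A discrepancy algorithm can balance the bundles if it is told what they are. In general, however, \eqref{eq:goal} has exponentially many constraints, and we have no efficient way to find a violated one. We therefore look for a short list of constraints such that a sufficiently random solution to the list satisfies all the others.

\subsubsection{Listing Connected Quotients}

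Let $L$ be a large constant times $\log(1/p)$, and sample elements at rate $Lp$. The elements not spanned by the sample form a quotient. This quotient splits into connected components in the matroid sense; in the example, these are the bundles that the sample missed. Our list $\cK$ consists of the components seen in polynomially many samples.

We want the components to be small. We also want each element $e$ to have small \emph{load}, meaning $\sum_{K\in\cK,\,K\ni e}e^{-Lp|K|/4}\le1$. Small loads are what the Lovett--Meka walk needs. Together the two conditions also force the list to stop growing, so that a fresh sample usually produces only listed components. When either condition fails, we set aside a randomly chosen offending component and start again. Elements that are set aside keep their weights.

\subsubsection{Why Few Elements Are Set Aside}

Any particular component $K$ is chosen with probability at most $e^{-Lp|K|/4}$. An execution that sets aside $s$ elements therefore makes choices of entropy about $Lps/4$.

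On the other hand, we show that these choices are essentially determined by $O(n\log(1/p))$ bits. The removed components are spanned by the trees of a forest in a bipartite graph, and all edges of this graph point the same way in time. As a result, the \emph{degrees} of the forest determine its components. Comparing the two bounds gives $s=O(n/p)$.

\subsubsection{Quotients That Are Not on the List}

Fix a quotient $B$. With probability about $e^{-Lp|B|}$ the sample misses $B$, and then $B$ is unspanned. But many unrelated elements are also unspanned, and locating $B$ among them can cost a factor $\log n$.

We only locate the part of $B$ that the list does not explain. Add to the sample a smallest set $Z$ after which all components are listed. This set depends on the sample alone. It is small, because putting back the missed elements of $B$ would work. The elements that become spanned because of $Z$ form a container of size $O(|B|)$ and rank $O(p|B|)$. With the help of a second sample, the part of $B$ outside the container is a disjoint union of quotients lying in listed sets.

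The part inside the container, which we call the \emph{remainder}, can be guessed with probability $e^{-O(Lp|B|)}$. This bound has no factor depending on $n$. The output of the walk is subgaussian in every fixed direction, so a union bound handles the remainders.

\subsubsection{General Weights}

We apply the argument to each weight class, sampling heavier classes at geometrically larger rates. For the losses to sum to $O(n/p)$ over all classes, we charge the removed elements to the rank that a sample \emph{fails} to span. For this reason we allow non-uniform sampling rates throughout.

\subsection{Organization}

Section~\ref{sec:prelim} collects definitions and known results. Section~\ref{sec:family} constructs the list, and Section~\ref{sec:decomp} proves the decomposition theorem. Section~\ref{sec:sparsify} proves Theorem~\ref{thm:main}, and Section~\ref{sec:apps} derives the other results.

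\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions}

Let $M$ be a matroid on $E$, with rank function $\rk$ and closure operator $\spn$. We write $M|F$ for a restriction and $M/Y$ for a contraction. For $f:E\to\R$ and $A\subseteq E$, we write $f(A)=\sum_{e\in A}f_e$. Running times count arithmetic operations, random draws and oracle calls.

\begin{definition}
A \emph{quotient} of $M$ is a set of the form $U(Y):=E\setminus\spn(Y)$ with $Y\subseteq E$. Weights $\hat w\ge0$ are a \emph{$(1\pm\eps)$ sparsifier} of $w$ if $\hat w(B)\in(1\pm\eps)w(B)$ for every quotient $B$. For $A\subseteq E$, put $\kappa(A)=\rk(E)-\rk(E\setminus A)$.
\end{definition}

\begin{definition}
For a quotient $Q$, let $M_Q=M/(E\setminus Q)$. This is a loopless matroid on $Q$ of rank $\kappa(Q)$. The \emph{components} of $Q$ are the connected components of $M_Q$. The empty quotient has no components. A quotient is \emph{connected} if it has exactly one component.
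\end{definition}

The \emph{fundamental graph} of a matroid with respect to a basis $J$ is the bipartite graph on the ground set that joins each $e\notin J$ to the other elements of the unique circuit in $J\cup\{e\}$.

Throughout, $p,\gamma\in(0,1/8]$ are parameters, and
\[
\ell=\ln(1/p),\qquad L=C\ell,
\]
where $C$ is a sufficiently large absolute constant.

\begin{definition}
\emph{Rates} are numbers $\mu_e\ge p$, one for each $e\in E$. Give each element an independent exponential clock of rate $\mu_e$, and let $R_t$ be the set of elements whose clocks have rung by time $t$. The \emph{defect} of $(M,\mu)$ is
\[
d=\rk(E)-\Ex\,\rk(R_1).
\]
\end{definition}

For every fixed set $A$, we have $|A|\le\mu(A)/p$, $\Ex|R_t\cap A|\le t\mu(A)$, and $\Pr[R_t\cap A=\emptyset]=e^{-t\mu(A)}$. Conditioned on missing $A$, the set $R_t$ has the law of $R_t\setminus A$. For $t\ge1$, each element lies in $R_t$ with probability at least $p/2$. Removing an element lowers the rank by at most one, so
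\begin{equation}\label{eq:defect}
\rk(E)-\Ex\,\rk(R_1\setminus A)\le d+\mu(A).
\end{equation}
The rank of a growing set increases exactly when an unspanned element arrives. Hence, for fixed sets $A$ and $B$,
\begin{equation}\label{eq:deriv}
\frac{\mathrm d}{\mathrm dt}\,\Ex\,\rk\big(A\cup(R_t\setminus B)\big)=\Ex\,\mu\Big(U\big(A\cup(R_t\setminus B)\big)\setminus B\Big).
\end{equation}

\subsection{Useful Notions from Prior Work}

We use the following standard facts about matroids; see \cite[Chapters 3 and 4]{Oxl11}.

\begin{fact}\label{fact:matroid}
Let $Q$ be a quotient of $M$.
\begin{enumerate}
\item[(a)] For $F\subseteq E$, the set $Q\cap F$ is a quotient of $M|F$. For $Y\subseteq E\setminus Q$, the set $Q$ is a quotient of $M/Y$. A union of quotients is a quotient.
\item[(b)] The quotients of $M$ contained in $Q$ are exactly the quotients of $M_Q$.
\item[(c)] Each component $K$ of $Q$ is a connected quotient, and $M_K=M_Q|K$. If $B\subseteq Q$ is a quotient, then so is $B\cap K$.
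\item[(d)] The connected components of a matroid are those of its fundamental graph with respect to any basis. In particular, they can be computed in polynomial time.
\item[(e)] A matroid of rank at most $k$ on $s$ elements has at most $\sum_{j\le k}\binom sj\le p^{-k}e^{ps}$ quotients, since each flat is the span of at most $k$ elements.
\end{enumerate}
\end{fact}

Part (c) holds because $M_Q$ is the direct sum of its components. The inequality in (e) follows by expanding $(1+p)^s$.

\begin{theorem}[\cite{LM15}]\label{thm:LM}
Let $G$ be a finite set, let $v_1,\dots,v_s\in\R^G$, let $\delta\in(0,0.1)$, and let $c_1,\dots,c_s\ge0$ satisfy $\sum_j\exp(-c_j^2/16)\le|G|/16$. In time $\poly(s,|G|,1/\delta)$ one can sample a vector $x\in\R^G$ with the following properties.
\begin{enumerate}
\item[(a)] With probability at least $0.1$, we have $x\in[-1,1]^G$, $|\langle x,v_j\rangle|\le c_j\|v_j\|_2$ for all $j$, and $|x_e|\ge1-\delta$ for at least half of the elements $e\in G$.
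\item[(b)] For every fixed $v\in\R^G$ and $\lambda>0$, $\ \Pr\big[|\langle x,v\rangle|>\lambda\|v\|_2\big]\le2\exp(-3\lambda^2/32)$.
\end{enumerate}
\end{theorem}

Part (a) is the Main Partial Coloring Lemma of \cite{LM15}, started at the origin. Part (b) is the martingale tail bound used in its proof. Indeed, $x$ is a sum of $16/(3\eta^2)$ steps for a small step size $\eta$, and each step is $\eta$ times a standard Gaussian vector in a subspace determined by the past. Thus $\Ex\exp\langle x,v\rangle\le\exp(\frac83\|v\|_2^2)$ for all $v$.

\section{Building a Local Family}\label{sec:family}

The following definition records the properties that we need from the list.

\begin{definition}
Given a family $\cK$ of connected quotients, call $Y\subseteq E$ \emph{tame} if every component of $U(Y)$ belongs to $\cK$. We call $\cK$ a \emph{local family} for $(M,\mu)$ if:
\begin{enumerate}
\item[(L1)] $\Ex[\rk(R_t)-\rk(R_t\setminus A)]\le16\mu(A)$ for all $A\subseteq E$ and $t\ge0$;
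\item[(L2)] every $e\in E$ has \emph{load} $\Lambda_e:=\sum_{K\in\cK,\,K\ni e}e^{-L\mu(K)/4}$ at most $1$;
\item[(L3)] $R_L$ is tame with probability at least $1-\gamma$.
\end{enumerate}
\end{definition}

Letting $t\to\infty$ in (L1) gives
\begin{equation}\label{eq:strength}
\kappa(A)\le16\mu(A)\ \text{ for all }A,\qquad\text{and hence}\qquad\mu(B)\ge\tfrac1{16}\ \text{ for every nonempty quotient }B.
\end{equation}
Let $m\ge1$ be an upper bound on $|E|$, and put
\[
N=\lceil100m^3/\gamma^2\rceil,\qquad D=\frac2L\ln(mN).
\]
The goal of this section is the next theorem.

\begin{theorem}\label{thm:family}
Let $(M,\mu)$ have defect $d$. In time $\poly(m/\gamma)$, Algorithm~\ref{alg:peel} returns a set $F\subseteq E$ and a family $\cK$ whose members satisfy $\mu(K)\le D$. There is an event $\cE$, of probability at least $1-\gamma$, on which $\cK$ is a local family for $(M|F,\mu)$, and
\[
\Ex\big[\mu(E\setminus F)\,\one_{\cE}\big]\le3d+p^2.
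\]
\end{theorem}

\subsection{The Peeling Algorithm}

\begin{algo}[FindLocalFamily$(M,\mu)$]\label{alg:peel}
Start with $F=E$ and repeat the following iteration. All samples, spans and components are taken in the current matroid $M|F$, and all samples are independent.
\begin{enumerate}
\item Draw $N$ copies of $R_8$. If some $e\in F$ is unspanned in more than $3N/8$ of them, delete one such $e$ from $F$ and begin the next iteration.
\item Draw $N$ copies of $R_L$. Let $\cK$ be the set of all components of the resulting quotients $U(R_L)$. If some $K\in\cK$ has $\mu(K)>D$, delete one such $K$ from $F$ and begin the next iteration.
\item If some element has load greater than $1$, fix one such element $e$, called the \emph{root}. Choose $K\in\cK$ containing $e$ with probability $e^{-L\mu(K)/4}/\Lambda_e$, delete $K$ from $F$, and begin the next iteration.
\item Return $F$ and $\cK$.
\end{enumerate}
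\end{algo}

There are at most $m+1$ iterations, so the running time is $\poly(m/\gamma)$. We first check that the output is a local family.

\begin{claim}\label{clm:L1}
If $\Pr[e\notin\spn(R_8)]\le1/2$ for every element $e$, then (L1) holds.
\end{claim}

\begin{proof}
By memorylessness, $R_t$ can be coupled to contain $\lfloor t/8\rfloor$ independent copies of $R_8$. So $\tau_e(t):=\Pr[e\notin\spn(R_t)]\le2^{-\lfloor t/8\rfloor}$. Build a basis $I$ greedily, in the order in which the clocks ring. An element $e$ enters $I$ at rate $\mu_e$ for as long as it is unspanned, so
\[
\Pr[e\in I]=\mu_e\int_0^\infty\tau_e(t)\,\mathrm dt\le16\mu_e.
\]
Since $I\cap R_t$ is a basis of $R_t$, we have $\rk(R_t)-\rk(R_t\setminus A)\le|I\cap A|$. Now take expectations.
\end{proof}

Let $\cE$ be the event that neither of the following happens in any iteration:
\begin{enumerate}
\item[(i)] in Step 1, the fraction of samples that leave some $e$ unspanned differs from $\Pr[e\notin\spn(R_8)]$ by more than $1/8$;
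\item[(ii)] Step 2 produces a family with $|\cK|\le\gamma N/2$ that violates (L3).
\end{enumerate}

\begin{claim}\label{clm:event}
We have $\Pr[\cE]\ge1-\gamma$. On $\cE$, the current matroid satisfies (L1) whenever Step 2 is reached, and the output is a local family.
\end{claim}

\begin{proof}
Fix an iteration. By Hoeffding's inequality, (i) has probability at most $2me^{-N/32}$.

For (ii), reveal the samples of Step 2 one at a time. Let $q_j$ be the probability that a fresh sample gives a component not seen in the first $j$ samples. This is nonincreasing in $j$. Let $\xi_j=1$ if sample $j$ gives a new component or if $q_{j-1}\le\gamma$, and let $\xi_j=0$ otherwise. Given the past, $\xi_j=1$ with probability at least $\gamma$. If (ii) occurs, then all $q_j$ exceed $\gamma$, so $\sum_j\xi_j\le|\cK|\le\gamma N/2$. By a Chernoff bound, this has probability at most $e^{-\gamma N/8}$. The first assertion follows, since $(m+1)(2me^{-N/32}+e^{-\gamma N/8})\le\gamma$.

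On $\cE$, Claim~\ref{clm:L1} applies whenever Step 1 deletes nothing. The output satisfies (L2) by construction. Its members have $\mu(K)\le D$, so summing the loads gives
\[
|\cK|\le me^{LD/4}=m\sqrt{mN}\le\gamma N/2.
\]
As (ii) did not occur, (L3) holds.
\end{proof}

\subsection{Analysis of the Deleted Set}

From now on $F$ denotes the final set. Let $T_1$ be the set of elements deleted in Step 1, let $T_2$ be the set deleted in Steps 2 and 3, and put $T=T_1\cup T_2=E\setminus F$. Samples and spans refer to the original matroid $M$.

\begin{claim}\label{clm:T1}
On $\cE$, we have $\mu(T)\le d+2\mu(T_2)$.
\end{claim}

\begin{proof}
For $A\subseteq E$, let $\psi(A)=\Ex\,\rk(R_8\cap A)$, where $R_8$ is a fresh sample. Suppose that Step 1 deletes $e$ from the current set $A$. On $\cE$, we have $\tau:=\Pr[e\notin\spn(R_8\cap A)]\ge1/4$. Let $q$ be the probability that $R_8\cap(A\setminus\{e\})$ does not span $e$. Then $\tau=e^{-8\mu_e}q$, and
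\[
\psi(A)-\psi(A\setminus\{e\})=(1-e^{-8\mu_e})q=(e^{8\mu_e}-1)\tau\ge2\mu_e.
\]
The other deletions do not increase $\psi$. Hence, by \eqref{eq:defect},
\[
2\mu(T_1)\le\psi(E)-\psi(F)\le d+\mu(T).
\]
This gives $\mu(T_1)\le d+\mu(T_2)$.
\end{proof}

It remains to bound $\mu(T_2)$. To do so, we assign a short \emph{signature} to each possible execution. All arbitrary choices below are made by a fixed rule.

Let $E=F_1\supset F_2\supset\dots\supset F$ be the successive ground sets. Choose a basis $I$ of $M$ such that $I\cap F_a$ is a basis of $F_a$ for every $a$; this is done by extending a basis of $F$ step by step. Put
\[
W=E\setminus\spn(F),\qquad J=I\setminus F.
\]
Then $W\subseteq T$ is a quotient, and $J$ is a basis of $M_W$. Let $\Gamma$ be the fundamental graph of $M_W$ with respect to $J$. It depends only on $(W,J)$. The neighbors of $e\in W\setminus J$ in $\Gamma$ are the elements of $J$ in the circuit of $M$ contained in $I\cup\{e\}$.

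Let $a(v)$ be the iteration in which $v\in W$ is deleted. Each $e\in W\setminus J$ is spanned by $I\cap F_{a(e)}$. Therefore
\begin{equation}\label{eq:order}
a(j)\ge a(e)\qquad\text{for every edge }\{e,j\}\text{ of }\Gamma\text{ with }j\in J.
\end{equation}

Suppose that iteration $a$ deletes a set $K$ in Step 2 or 3. Then $K$ is a connected quotient of $M|F_a$. It is disjoint from $\spn(F_{a+1})$, so $K\subseteq W$. The connected matroid $(M|F_a)/F_{a+1}$ has basis $J\cap K$, and its fundamental graph is the induced subgraph $\Gamma[K]$. So $\Gamma[K]$ is connected.

Choose a minimal subtree of $\Gamma[K]$ that contains $J\cap K$ and, in the case of Step 3, the root. Say that it has $k=|J\cap K|$ vertices in $J$ and $g$ other vertices. By minimality, each of the latter, except possibly the root, has degree at least two. Counting edges gives $k+g-1\ge2g-1$. Thus $g\le k$, and the tree has fewer than $2k$ edges.

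Let $\Phi$ be the forest on vertex set $W$ formed by all these trees. The \emph{signature} of the execution is
\[
\sigma=(W,\ J,\ \deg_\Phi).
\]
The degrees sum to at most $4|J|$. The signature records neither the edges of $\Phi$ nor the order of the deletions. Nevertheless:

\begin{claim}\label{clm:degrees}
The signature determines the partition of $W$ into the components of $\Phi$.
\end{claim}

\begin{proof}
Take two executions with the same signature. Their forests $\Phi$ and $\Phi'$ lie in the same graph $\Gamma$. Let $a(\cdot)$ be the deletion times of the first execution. Since the degrees agree,
\[
\sum_{\{e,j\}\in\Phi'}\big(a(j)-a(e)\big)
=\sum_{j\in J}\deg(j)\,a(j)-\sum_{e\in W\setminus J}\deg(e)\,a(e)
=\sum_{\{e,j\}\in\Phi}\big(a(j)-a(e)\big)=0.
\]
By \eqref{eq:order}, every term on the left is zero. So the two ends of any edge of $\Phi'$ are deleted together in the first execution. Both have positive degree, so both lie on the tree of $\Phi$ chosen for that iteration. Thus every component of $\Phi'$ lies in a component of $\Phi$. The converse holds by symmetry.
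\end{proof}

We call the parts of this partition the \emph{blocks} of $\sigma$. Next we count signatures.

\begin{claim}\label{clm:count}
For $b>0$, there are at most $2\exp(13\ell(d+b))$ signatures with $\mu(W)\le b$.
\end{claim}

\begin{proof}
Put $h=d+b$, and fix a quotient $W$ with $\mu(W)\le b$. By \eqref{eq:defect}, we have $\kappa(W)\le h$ and $\Ex[\rk(E\setminus W)-\rk(R_1\setminus W)]\le h$.

Let $R$ and $R'$ be independent copies of $R_1$. By Markov's inequality, with probability at least $e^{-b}/2$ the set $R$ misses $W$ and can be completed to a spanning set of $E\setminus W$ by at most $2h$ elements of $E\setminus W$. With probability at least $e^{-b}(p/2)^{2h}$, the set $R'$ misses $W$ and contains these elements. In that case $U(R\cup R')=W$. These events are disjoint for distinct $W$, so there are at most $2e^{2b}(2/p)^{2h}$ choices for $W$.

Given $W$, we have $|W|\le b/p$ and $|J|=\kappa(W)\le h$. So there are at most $p^{-h}e^b$ choices for $J$. The number of nonnegative integer functions on $W$ with sum at most $4h$ is at most
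\[
p^{-4h}\Big(\sum_{j\ge0}p^j\Big)^{|W|}\le p^{-4h}e^{2b}.
\]
The product of the three bounds is at most $2e^{13\ell h}$.
\end{proof}

Finally, a given signature is unlikely to come with a large deleted set.

\begin{claim}\label{clm:unlikely}
For every signature $\sigma$ and every $u>0$,
\[
\Pr[\text{the signature is }\sigma\text{ and }\mu(T_2)\ge u]\le4e^{-Lu/4}.
\]
\end{claim}

\begin{proof}
Fix $\sigma=(W,J,\deg)$. For a set $A\subseteq E$ and a block $P$ of $\sigma$, define
\[
K(A,P)=A\setminus\spn\Big((E\setminus W)\cup\big((J\cap A)\setminus P\big)\Big).
\]
Consider a deletion from the current set $A$ in Step 2 or 3. Say that it \emph{agrees} with $\sigma$ if the deleted set is $K(A,P)$ for some block $P$, where in Step 3 the block $P$ must contain the root. Agreement is decided at the time of the deletion.

In an execution with signature $\sigma$, all these deletions agree with $\sigma$. Indeed, let $P$ be the vertex set of the tree chosen for iteration $a$. Then $(J\cap F_a)\setminus P=J\cap F_{a+1}$, and this set together with $E\setminus W$ has span equal to $\spn(F_{a+1})$. Since $F_{a+1}$ is a flat of $M|F_a$, we get $K(F_a,P)=F_a\setminus F_{a+1}$.

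Assign a factor to each iteration. If it deletes $K$ in Step 2 or 3, the factor is $e^{L\mu(K)/4}$ when the deletion agrees with $\sigma$, and $0$ otherwise. Every other iteration has factor $1$. We bound the expected factor given the previous iterations, which fix the current set $A$.

A fixed set $K$ appears in $\cK$ only if one of the $N$ samples misses it. This has probability at most $Ne^{-L\mu(K)}$. There are at most $m$ sets $K(A,P)$, and Step 2 deletes only sets with $\mu(K)>D$. So Step 2 contributes at most
\[
mNe^{-3LD/4}=(mN)^{-1/2}\le1/m.
\]
In Step 3, once the samples and the root $e$ are fixed, at most one set $K$ agrees with $\sigma$. It is chosen with probability at most $e^{-L\mu(K)/4}/\Lambda_e$, so the conditional expected factor is at most $1$.

Thus each factor has conditional expectation at most $1+1/m$. The product of all factors has expectation at most $(1+1/m)^{m+1}\le4$. On the event in the claim, the product is at least $e^{Lu/4}$. Markov's inequality finishes the proof.
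\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By Claim~\ref{clm:event}, only the expectation remains to be bounded. Let $u_0=\max\{d,1/16\}$ and $u\ge u_0$. If $\cE$ holds and $\mu(T_2)<2u$, then $\mu(W)\le\mu(T)\le5u$ by Claim~\ref{clm:T1}. Claims~\ref{clm:count} and~\ref{clm:unlikely} then give
\[
\Pr\big[\cE\text{ and }u\le\mu(T_2)<2u\big]\le2e^{78\ell u}\cdot4e^{-Lu/4}\le8p^{Cu/8}
\]
for large $C$. On $\cE$, every set deleted in Step 2 or 3 has $\mu(K)\ge1/16$, by \eqref{eq:strength}. So $\mu(T_2)<u_0$ implies $\mu(T_2)\le d$. Summing over $u=2^ju_0$, we obtain
\[
\Ex[\mu(T_2)\one_\cE]\le d+\sum_{j\ge0}16\cdot2^ju_0\cdot p^{C2^ju_0/8}\le d+p^2/2
\]
for large $C$. Now apply Claim~\ref{clm:T1} once more.
\end{proof}

\section{Decomposing Quotients}\label{sec:decomp}

A local family describes the quotients that a typical sample leaves unspanned. We now show that it also controls all other quotients. Fix a local family $\cK$ for a matroid $M$ on $E$ with rates $\mu$.

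\begin{definition}\label{def:remainder}
A \emph{remainder} of a quotient $B$ is a set $B_0\subseteq B$ such that $B\setminus B_0$ is a disjoint union of quotients $B_1,\dots,B_q$, where $B_a\subseteq K_a$ for some $K_a\in\cK$ and
\[
\sum_{a=1}^q\mu(K_a)\le10\mu(B).
\]
\end{definition}

\begin{theorem}\label{thm:decomp}
There is a random set $\Xi\subseteq E$ with $\Pr[\Xi\ne\emptyset]\le\gamma$ such that, for every nonempty quotient $B$,
\[
\Pr[\Xi\text{ is a remainder of }B]\ge e^{-2L\mu(B)}.
\]
\end{theorem}

\subsection{Guessing a Remainder}

For each $Y\subseteq E$, fix a set $Z(Y)$ of minimum cardinality such that $Y\cup Z(Y)$ is tame. Such a set exists because $E$ is tame. The following experiment defines $\Xi$. It is used only in the analysis, so it need not be efficient.

\begin{algo}[GuessRemainder]\label{alg:guess}\leavevmode
\begin{enumerate}
\item Draw a copy $Y$ of $R_L$, and put $Z=Z(Y)$.
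\item Independently, draw $t$ uniformly from $[1,2]$, and draw a copy $S$ of $R_t$.
\item Put $V=\spn(Y\cup S\cup Z)\setminus\spn(Y\cup S)$.
\item Let $\Xi$ be a uniformly random quotient of the matroid $\big(M/(Y\cup S)\big)|V$.
\end{enumerate}
\end{algo}

If $Y$ is tame, then $Z$, $V$ and $\Xi$ are empty. So (L3) gives $\Pr[\Xi\ne\emptyset]\le\gamma$.

\subsection{Analysis of the Guess}

Fix a nonempty quotient $B$, and put $b=\mu(B)$. By \eqref{eq:strength}, $b\ge1/16$. Given $Y$, let $K_1,\dots,K_q$ be the components of $U(Y\cup Z)$ that meet $B$. They belong to $\cK$. Call $Y$ \emph{good} if
\[
Y\cap B=\emptyset,\qquad|Z|\le128b,\qquad\sum_a\mu(K_a)\le10b.
\]

\begin{claim}\label{clm:goodY}
The set $Y$ is good with probability at least $e^{-Lb}/2$.
\end{claim}

\begin{proof}
The set $Y$ misses $B$ with probability $e^{-Lb}$. Conditioned on this, we may write $Y=R\setminus B$, where $R$ is an unconditioned copy of $R_L$.

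Adding $\rk(R)-\rk(Y)$ elements to $Y$ gives a set with the same span as $R$. So if $R$ is tame, then $|Z|\le\rk(R)-\rk(R\setminus B)$. By (L3), (L1) and Markov's inequality, $|Z|>128b$ has probability at most $\gamma+1/8\le1/4$.

Call $K\in\cK$ \emph{outlying} if it meets $B$ and $\mu(K\setminus B)\ge\mu(K)/2$. An outlying set misses $Y$ with probability at most $e^{-L\mu(K)/2}$. The sum of $\mu(K)$ over the outlying sets that miss $Y$ therefore has expectation at most
\[
\sum_{e\in B}\ \sum_{K\in\cK,\,K\ni e}\mu(K)e^{-L\mu(K)/2}\le|B|\max_{z\ge1/16}ze^{-Lz/4}\le p|B|\le b.
\]
Here we used (L2), \eqref{eq:strength}, and the fact that $C$ is large. With probability at least $7/8$, this sum is at most $8b$.

The sets $K_a$ miss $Y$ and are pairwise disjoint. Those that are not outlying satisfy $\mu(K_a)\le2\mu(K_a\cap B)$, so together they contribute at most $2b$. Hence $Y$ is good with conditional probability at least $1-1/4-1/8\ge1/2$.
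\end{proof}

Fix a good $Y$. By Fact~\ref{fact:matroid}(c) and \eqref{eq:strength}, the rank of $\bigcup_aK_a$ in $M/(Y\cup Z)$ is $\sum_a\kappa(K_a)\le160b$. We can therefore fix a set $X\subseteq\bigcup_aK_a\setminus B$ such that
\begin{equation}\label{eq:X}
|X|\le160b\qquad\text{and}\qquad\bigcup_aK_a\setminus B\ \subseteq\ \spn(Y\cup Z\cup X).
\end{equation}
Call $S$ \emph{good} if $S\cap B=\emptyset$, $X\subseteq S$, and $\mu(V)\le257b$.

\begin{claim}\label{clm:goodS}
Given a good $Y$, the set $S$ is good with probability at least $\frac12e^{-2b}(p/2)^{160b}$.
\end{claim}

\begin{proof}
For each $t\in[1,2]$, the first two conditions hold with probability at least $e^{-2b}(p/2)^{160b}$. Conditioned on them, $S$ has the law of $S_t:=X\cup(R_t\setminus B)$. Let $V_t$ be the corresponding set $V$, and define
\[
g(t)=\Ex\big[\rk(Y\cup S_t\cup Z)-\rk(Y\cup S_t)\big].
\]
Then $0\le g(t)\le|Z|\le128b$. Applying \eqref{eq:deriv} to both terms gives $g'(t)=-\Ex\,\mu(V_t\setminus B)$. Hence
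\[
\int_1^2\Ex\,\mu(V_t\setminus B)\,\mathrm dt=g(1)-g(2)\le128b.
\]
By Markov's inequality, $\int_1^2\Pr[\mu(V_t\setminus B)\le256b]\,\mathrm dt\ge1/2$. The claim follows.
\end{proof}

\begin{claim}\label{clm:remainder}
If $Y$ and $S$ are good, then $B\cap V$ is a remainder of $B$, and $\Xi=B\cap V$ with conditional probability at least $p^{128b}e^{-257b}$.
\end{claim}

\begin{proof}
The flat $E\setminus B$ contains $Y\cup S$, so $B$ is disjoint from $\spn(Y\cup S)$. Writing $Q=U(Y\cup S\cup Z)$, we get $B\setminus V=B\cap Q$.

The quotient $Q$ is contained in $U(Y\cup Z)$. So each set $B_a:=Q\cap K_a$ is a quotient, by Fact~\ref{fact:matroid}(c), and these disjoint sets cover $B\cap Q$. By \eqref{eq:X} and $X\subseteq S$, no element of $K_a\setminus B$ lies in $Q$. Thus $B_a\subseteq B$, and $B\setminus V$ is exactly the union of the $B_a$. Since $Y$ is good, $B\cap V$ is a remainder.

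By Fact~\ref{fact:matroid}(a), $B\cap V$ is a quotient of $(M/(Y\cup S))|V$. This matroid has rank at most $|Z|\le128b$ and at most $257b/p$ elements. By Fact~\ref{fact:matroid}(e), it has at most $p^{-128b}e^{257b}$ quotients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
By the three claims, $\Xi$ is a remainder of $B$ with probability at least
\[
\tfrac14\,e^{-Lb}\,e^{-259b}\,(p/2)^{160b}\,p^{128b}.
\]
Since $b\ge1/16$ and $L=C\ln(1/p)$, this is at least $e^{-2Lb}$ for large $C$.
\end{proof}

\section{Building Sparsifiers of Linear Size}\label{sec:sparsify}

The main step toward Theorem~\ref{thm:main} is a procedure that removes a constant fraction of the elements.

\begin{theorem}\label{thm:round}
Let $M$ be a matroid of rank at most $n$ on $m\ge512n$ elements, where $n\ge1$. Let $w$ be positive weights, let $p=64n/m$, and let $\gamma\le1/(8m)$. In time $\poly(m/\gamma)$, Algorithm~\ref{alg:round} either rejects or returns nonnegative weights $\hat w$ with at most $7m/8$ nonzero entries. It returns weights with probability at least $1/40$. The probability that it returns weights that are not a $(1\pm450\sqrt{Lp})$ sparsifier of $w$ is at most $2m\gamma$.
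\end{theorem}

\subsection{One Round of Sparsification}

For each integer $i$, let
\[
E_i=\{e:4^i\le w_e<4^{i+1}\},\qquad E_{\ge i}=\bigcup_{j\ge i}E_j.
\]
Give $M|E_{\ge i}$ the rates
\[
\mu^i_e=p\,2^{j-i}\qquad(e\in E_j,\ j\ge i),
\]
and write $R^i_t$ for the corresponding sample. We call $i$ a \emph{class} if $E_i\ne\emptyset$. There are at most $m$ classes.

\begin{algo}[SparsifyOnce$(M,w)$]\label{alg:round}\leavevmode
\begin{enumerate}
\item For each class $i$, draw a copy $Y_i$ of $R^i_2$, and put $E'_i=E_{\ge i}\cap\spn(Y_i)$. Run Algorithm~\ref{alg:peel} on $(M|E'_i,\mu^i)$ to obtain $F_i$ and $\cK_i$.
\item Put $G_i=E_i\cap F_i$ and $G=\bigcup_iG_i$. Reject if $|G|<m/2$.
\item For $A\subseteq F_i$, let $v_{i,A}\in\R^G$ have entry $w_e/4^{i+1}$ for $e\in A\cap G_i$, and $0$ elsewhere. For each class $i$, each $K\in\cK_i$ that meets $G_i$, and each $X\subseteq K$ with $|X|\le16\mu^i(K)$, form the set
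\[
Q=K\setminus\spn\big((F_i\setminus K)\cup X\big).
\]
Add the constraint vector $v_{i,Q}$ with threshold $4\sqrt{L\mu^i(K)}$.
\item Sample $x$ using Theorem~\ref{thm:LM}, with these constraints and $\delta=p/2$. Reject if the hypothesis of that theorem fails, or if $x$ does not satisfy the conclusion of its part (a).
\item Negate $x$ if necessary, so that at least $|G|/4$ entries are at most $-1+\delta$. Set $\hat w_e=0$ for these elements, $\hat w_e=(1+x_e)w_e$ for the rest of $G$, and $\hat w_e=w_e$ outside $G$. Return $\hat w$.
\end{enumerate}
\end{algo}

The number of sets $X$ considered for one $K$ is at most
\begin{equation}\label{eq:subq}
p^{-16\mu^i(K)}e^{\mu^i(K)}\le e^{17\ell\mu^i(K)}\le e^{17\ell D}\le mN.
\end{equation}
Also $1/\delta\le m$. So the running time is $\poly(m/\gamma)$. Any returned weights vanish on at least $|G|/4\ge m/8$ elements.

\subsection{Analysis of One Round}

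Let $\cE$ be the intersection, over all classes, of the events from Theorem~\ref{thm:family}. Then $\Pr[\cE]\ge1-m\gamma\ge7/8$. On $\cE$, each $\cK_i$ is a local family for $(M|F_i,\mu^i)$.

\begin{claim}\label{clm:G}
With probability at least $1/4$, the event $\cE$ holds and $|G|\ge m/2$.
\end{claim}

\begin{proof}
For each integer $i$, let $\rho_i(t)=\Ex\,\rk(R^i_t)$ and $\Delta_i=\rho_i(2)-\rho_i(1)$. Since $\mu^{i-1}=2\mu^i$ on $E_{\ge i}$, we have $\rho_i(2)\le\rho_{i-1}(1)$. Thus $0\le\Delta_i\le\rho_{i-1}(1)-\rho_i(1)$, and telescoping gives $\sum_i\Delta_i\le n$.

Fix a class $i$, and put $A_i=E_{\ge i}\setminus E'_i$. By \eqref{eq:deriv}, the derivative $\rho_i'$ is nonincreasing and
\[
\Ex\,\mu^i(A_i)=\rho'_i(2)\le\Delta_i.
\]
Removing $A_i$ lowers the expected rank of a fresh copy of $R^i_1$ by at most $\mu^i(A_i)$. So the defect of $(M|E'_i,\mu^i)$ is at most $\rk(Y_i)-\rho_i(1)+\mu^i(A_i)$, which has expectation at most $2\Delta_i$. Theorem~\ref{thm:family} now gives
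\[
\Ex\big[\mu^i(E_{\ge i}\setminus F_i)\,\one_\cE\big]\le\Delta_i+6\Delta_i+p^2.
\]
Every element of $E_i$ has $\mu^i_e=p$. Summing over the classes,
\[
\Ex\big[|E\setminus G|\,\one_\cE\big]\le\frac{7n}p+mp\le\frac{7m}{64}+\frac m8\le\frac m4.
\]
By Markov's inequality, $\Pr[\cE\text{ and }|G|<m/2]\le1/2$. The claim follows from $\Pr[\cE]\ge7/8$.
\end{proof}

For the next two claims, fix an outcome of Step 1 in which $\cE$ holds and $|G|\ge m/2$.

\begin{claim}\label{clm:LM}
The constraints satisfy the hypothesis of Theorem~\ref{thm:LM}.
\end{claim}

\begin{proof}
By \eqref{eq:subq}, the sum of $\exp(-c^2/16)$ over all thresholds $c$ is at most
\[
\sum_i\sum_{e\in G_i}\ \sum_{K\in\cK_i,\,K\ni e}e^{17\ell\mu^i(K)}e^{-L\mu^i(K)}.
\]
Since $\mu^i(K)\ge1/16$ and $C$ is large, each term is at most $\frac1{16}e^{-L\mu^i(K)/4}$. By (L2), the total is at most $|G|/16$.
\end{proof}

\begin{claim}\label{clm:disc}
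With probability at least $1-m\gamma$ over $x$, the following holds. If $x$ satisfies the constraints of Step 3, then for every class $i$ and every quotient $B$ of $M|F_i$,
\[
|\langle x,v_{i,B}\rangle|\le56\sqrt{L/p}\ \mu^i(B).
\]
\end{claim}

\begin{proof}
Fix a class $i$. For every $A\subseteq F_i$, we have $\|v_{i,A}\|_2^2\le|A\cap G_i|\le\mu^i(A)/p$. Let $\Xi$ be the random set of Theorem~\ref{thm:decomp} for $(M|F_i,\mu^i)$ and $\cK_i$, drawn independently of $x$.

For $b\in\{2^k/16:k=0,1,\dots\}$, call a set $A\subseteq F_i$ \emph{$b$-bad} if
\[
\mu^i(A)\le b\qquad\text{and}\qquad|\langle x,v_{i,A}\rangle|>8b\sqrt{L/p}.
\]
By Theorem~\ref{thm:LM}(b) with $\lambda=8\sqrt{Lb}$, a fixed set is $b$-bad with probability at most $2e^{-6Lb}$. The empty set is never bad, and $\Pr[\Xi\ne\emptyset]\le\gamma$. Therefore
\[
\Ex_x\Pr_\Xi[\Xi\text{ is $b$-bad}]\le2\gamma e^{-6Lb}.
\]
By Markov's inequality, except with probability $\sum_b2\gamma e^{-4Lb}\le\gamma$ over $x$, we have
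\begin{equation}\label{eq:fewbad}
\Pr_\Xi[\Xi\text{ is $b$-bad}]<e^{-2Lb}\qquad\text{for all such }b.
\end{equation}

Suppose that $x$ satisfies \eqref{eq:fewbad} and the constraints. Let $B$ be a nonempty quotient of $M|F_i$, and choose $b$ with $\mu^i(B)\le b<2\mu^i(B)$. By Theorem~\ref{thm:decomp}, $\Xi$ is a remainder of $B$ with probability at least $e^{-2Lb}$. So $B$ has a remainder $B_0$ that is not $b$-bad. As $\mu^i(B_0)\le b$, this means that
\[
|\langle x,v_{i,B_0}\rangle|\le16\sqrt{L/p}\ \mu^i(B).
\]

Write $B\setminus B_0$ as the disjoint union of quotients $B_a\subseteq K_a$, as in Definition~\ref{def:remainder}. If $K_a$ misses $G_i$, then $v_{i,B_a}=0$. Otherwise, by Fact~\ref{fact:matroid}(b) and \eqref{eq:strength}, $B_a$ is one of the sets $Q$ formed from $K_a$ in Step 3. In both cases,
\[
|\langle x,v_{i,B_a}\rangle|\le4\sqrt{L\mu^i(K_a)}\cdot\sqrt{\mu^i(K_a)/p}=4\sqrt{L/p}\ \mu^i(K_a).
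\]
These terms sum to at most $40\sqrt{L/p}\,\mu^i(B)$, which gives the stated bound for class $i$. Take a union bound over the classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
By Claims~\ref{clm:G} and~\ref{clm:LM} and Theorem~\ref{thm:LM}(a), the algorithm returns weights with probability at least $\frac14\cdot\frac1{10}$.

Outside an event of probability $2m\gamma$, the bound of Claim~\ref{clm:disc} holds whenever the algorithm returns. It is unaffected by negating $x$. Let $B$ be a quotient of $M$. Each $B\cap F_i$ is a quotient of $M|F_i$, so
\begin{align*}
\Big|\sum_{e\in B\cap G}x_ew_e\Big|
&\le\sum_i4^{i+1}\,|\langle x,v_{i,B\cap F_i}\rangle|
\le\sum_i4^{i+1}\cdot56\sqrt{L/p}\,\sum_{j\ge i}p\,2^{j-i}|B\cap E_j|\\
&\le224\sqrt{Lp}\,\sum_j|B\cap E_j|\sum_{i\le j}2^{i+j}
\le448\sqrt{Lp}\,\sum_j4^j|B\cap E_j|
\le448\sqrt{Lp}\ w(B).
\end{align*}
Setting weights to zero in Step 5 changes the weight of $B$ by at most a further $\delta w(B)\le\sqrt{Lp}\,w(B)$.
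\end{proof}

\subsection{Iterating the Rounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\ge1$. Let $m^*=C'n\eps^{-2}\ln(2/\eps)$, where $C'$ is a large constant, so that $m^*\ge512n$. Put $s=\lceil40\ln(2m/\beta)\rceil$ and $\gamma=\beta/(8m^2s)$, where $m$ is the original number of elements.

While the support of the current weights has more than $m^*$ elements, restrict the matroid to this support and run Algorithm~\ref{alg:round} until it returns new weights. Give up after $s$ consecutive rejections. By Fact~\ref{fact:matroid}(a), a sparsifier for the restriction is also a sparsifier for the original matroid.

There are at most $m$ rounds, so the total time is $\poly(m/\beta)$. The probability that we give up, or that some returned weights violate the error bound of Theorem~\ref{thm:round}, is at most
\[
m(39/40)^s+ms\cdot2m\gamma\le\beta.
\]

Suppose that neither happens. A round that starts with $yn$ elements has error $O(\sqrt{\ln y/y})$, and this function decreases for $y\ge512$. Put $y^*=m^*/n$. Counting backward from the last round, round $k=0,1,\dots$ has $y\ge(8/7)^ky^*$. The errors therefore sum to at most
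\[
\sum_{k\ge0}O\left(\sqrt{\frac{k+\ln y^*}{(8/7)^k\,y^*}}\right)=O\left(\sqrt{\frac{\ln y^*}{y^*}}\right)=O\left(\eps\sqrt{\frac{\ln C'}{C'}}\right).
\]
For large $C'$, this is at most $\eps/2$. The weight of every quotient is then multiplied by a factor between $1-\eps/2$ and $e^{\eps/2}\le1+\eps$. The final support has at most $m^*$ elements.
\end{proof}

\section{Sparsifiers for Codes, Hypergraphs and Streams}\label{sec:apps}

In each application, we take $\beta$ to be inverse polynomial in the input size.

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Consider the linear matroid of $a_1,\dots,a_m$. It has rank at most $n$, and Gaussian elimination gives a rank oracle. For every $y\in\F^n$, the set $\{i:\langle a_i,y\rangle=0\}$ is a flat. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The Laplacian of the Cayley graph on $\F_2^n$ with generators $a_i$ and weights $w_i$ is diagonalized by the characters. Its eigenvalue at $y$ is $2\sum_{i:\langle a_i,y\rangle=1}w_i$. So Theorem~\ref{thm:code} gives a spectral sparsifier that is again a Cayley graph, as in \cite{KPS24a}.
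\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
We use the encoding of Guha, McGregor and Tench \cite{GMT15}. For each hyperedge $e$, choose a vertex $u_e\in e$, and put
\[
a_e=\one_e-|e|\cdot\one_{\{u_e\}}\in\mathbb Q^V.
\]
For $S\subseteq V$, the inner product $\langle a_e,\one_S\rangle$ equals $|e\cap S|$ if $u_e\notin S$, and $-|e\setminus S|$ if $u_e\in S$. It is therefore nonzero exactly when $S$ cuts $e$. So every cut is a quotient of the linear matroid of the vectors $a_e$, which has rank at most $n$. A $k$-cut is the union of the cuts defined by its parts, so it is a quotient too. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stream}]
By \cite[Theorems 1.1 and 1.2]{KPS25b}, a $(1\pm\eps/3)$ cut-sparsifier can be computed with high probability, from a stream with at most $k$ deletions, in $\widetilde O(nr\log(k+2)/\eps^2)$ bits. When the stream ends, apply Theorem~\ref{thm:hyper} to this sparsifier with error $\eps/3$. The combined error is at most $\eps$.
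\end{proof}

\end{document}
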